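\documentclass{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\ot}{\otimes}

\title{Stability of the $C^*$-algebras associated with braided Wick relations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the universal $C^*$-algebra $\mathbf A_T$ of the Wick relations with finitely many generators and a self-adjoint braided operator of coefficients $T$. In the range $-1\le T<1$ we prove that $\mathbf A_T$ does not change under continuous deformations of $T$ preserving $\dim\ker(1+T)$. This contains the stability of the twisted CCR. It also shows that $\mathbf A_T$ is the Cuntz--Toeplitz algebra whenever $\|T\|<1$, which settles the stability conjecture of J{\o}rgensen, Schmitt and Werner. In the whole range $\|T\|\le1$ we prove that the Fock representation is faithful as soon as the relations have a bounded representation.
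\end{abstract}

\section*{Introduction}
Many deformations of the canonical commutation relations (CCR) have a common form, introduced in \cite{jsw1}. Let $H=\mathbb C^d$ have the orthonormal basis $e_1,\dots,e_d$, and let $T$ be a self-adjoint operator on $H\ot H$. Write $T_i$ for $T$ acting on the factors $i,i+1$ of $H^{\ot n}$. The operator $T$ is \emph{braided} if $T_1T_2T_1=T_2T_1T_2$. We consider the relations
\begin{align}
a_i^*a_j&=\delta_{ij}1+\sum_{k,l}\langle T(e_j\ot e_k),e_i\ot e_l\rangle\, a_la_k^*,\label{wick}\\
\sum_{i,j}c_{ij}a_ia_j&=0\quad\text{whenever }\sum_{i,j}c_{ij}e_i\ot e_j\in\ker(1+T).\label{quad}
\end{align}
The second group is empty when $T>-1$. There are two basic braided examples.
\begin{itemize}
\item The $q_{ij}$-CCR of Bo\.zejko and Speicher \cite{bs}, $a_i^*a_j=\delta_{ij}1+q_{ij}a_ja_i^*$, where $q_{ji}=\overline q_{ij}$ and $|q_{ij}|\le1$. Here $T(e_j\ot e_i)=q_{ij}e_i\ot e_j$.
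\item The twisted CCR (TCCR) of Pusz and Woronowicz \cite{pw}, with $-1<\mu<1$. Here $T(e_i\ot e_i)=\mu^2e_i\ot e_i$, and for $i<j$
\[
T(e_i\ot e_j)=\mu e_j\ot e_i,\qquad T(e_j\ot e_i)=\mu e_i\ot e_j-(1-\mu^2)e_j\ot e_i.
\]
The eigenvalues are $\mu^2$ and $-1$, the latter with multiplicity $\binom d2$. The relations (\ref{quad}) read $a_ja_i=\mu a_ia_j$, $i<j$.
\end{itemize}

Proskurin and Samoilenko \cite{ps} proved that the universal $C^*$-algebra of the TCCR is independent of $\mu$ and that its Fock representation is faithful. A multiparameter version was studied in \cite{kpik}. For $\|T\|<\sqrt2-1$, J{\o}rgensen, Schmitt and Werner \cite{jsw} identified the universal algebra with the Cuntz--Toeplitz algebra $\mathcal E_d$, generated by $d$ isometries with orthogonal ranges. Their stability conjecture, in the form stated in \cite[Conjecture 1.1]{kuz}, asserts the same for all braided $T$ with $\|T\|<1$.

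The strongest results towards this conjecture known to us concern the case $q_{ij}=q$, and only the image of the Fock representation. This image is isomorphic to $\mathcal E_d$ for $|q|<0.44$ by Dykema and Nica \cite{dn}, and for $|q|<1$ by Kuzmin \cite{kuz}; see also \cite{kn}. Faithfulness of the Fock representation is left open in \cite{kuz}. It was proved for the $q_{ij}$-CCR when $|q_{ii}|<1$ and $|q_{ij}|=1$, $i\neq j$, in \cite{dpl}, and when $q_{ii}=0$ and $|q_{ij}|<1$ in \cite{kp}.

We treat all braided $T$ together. In Sec.~1 we show that the $C^*$-algebra $\mathbf F_T$ of the Fock representation is constant, up to unitary equivalence, along paths in the range $-1\le T<1$ with constant $\dim\ker(1+T)$ (Theorem~\ref{stab}). In Sec.~2 we determine, for $\|T\|\le1$, when bounded representations exist, and prove that the Fock representation is then always faithful (Theorem~\ref{faith}). The theorems of \cite{ps} and \cite{kuz} and the full stability conjecture follow (Corollaries~\ref{comp} and~\ref{conj}).

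\begin{remark}
The proof of stability uses a differential equation for the generators, in the spirit of free monotone transport \cite{gs} and of automorphic equivalence of gapped spin systems \cite{bmns}. The proof of faithfulness adapts Popescu's Poisson transform \cite{pop}; the difficulty is to show that the defect operator is positive in every representation.
\end{remark}

The universal $C^*$-algebra $\mathbf A_T$ is the separated completion of the unital $*$-algebra defined by (\ref{wick}), (\ref{quad}) in the seminorm $\sup_\pi\|\pi(x)\|$. The supremum runs over unital $*$-representations by bounded operators on nonzero Hilbert spaces. Throughout, $d<\infty$, and $T$ is self-adjoint and braided with $\|T\|\le1$.

\section{Stability of braided Wick relations.}
We first describe the Fock space in the quantum shuffle model (cf.\ \cite{ros}). For $\sigma\in S_n$ let $T_\sigma$ be the product of the $T_i$ along a reduced word for $\sigma$. Thus $T_{\sigma\tau}=T_\sigma T_\tau$ if no two tensor factors cross twice. We shall often use the following \emph{block rule}: if $\sigma$ moves some consecutive factors as a block, then $T_\sigma$ intertwines the $T_i$ inside this block with those inside its image.

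Let $C_{n,m}$ be the operator $T_\sigma$ that moves the first $n$ factors past the next $m$. Let $W_n=W_n^*$ be the one that reverses $n$ factors. Then
\[
C_{n,1}=T_1\cdots T_n,\qquad C_{n,m}^*=C_{m,n},\qquad W_{n+m}=C_{n,m}(W_n\ot W_m).
\]
The symbol $1_n$ is the identity on $n$ factors. Identity factors on the right are usually omitted.

Put $P_n=\sum_{\sigma\in S_n}T_\sigma$. We need two known facts: $P_n\ge0$ by \cite{bs}, and
\begin{equation}\label{ker}
\ker P_n=\sum_{i<n}\ker(1+T_i)
\end{equation}
by \cite[Theorem 2]{jps}. Let $E_n$ be the range of $P_n$ with the inner product of $H^{\ot n}$. Let $\F_n$ be the same space with the inner product $\langle P_n^{-1}u,v\rangle$. The operator $W_n$ commutes with $P_n$, and $C_{n,m}$ intertwines $P_n\ot P_m$ with $P_m\ot P_n$. So their restrictions have the same norms and adjoints for both inner products. We put $\omega_n=\|W_n|_{E_n}\|$.

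Let $\Delta_{n,m}\colon\F_{n+m}\to\F_n\ot\F_m$ be the inclusion. Let $\Sigma_{n,m}$ be the sum of $T_\sigma$ over the $(n,m)$-shuffles, that is, over the permutations increasing on the first $n$ and on the last $m$ positions. Then $P_{n+m}=\Sigma_{n,m}(P_n\ot P_m)$. Hence $\Sigma_{n,m}$ restricts to an associative surjective product $M_{n,m}\colon\F_n\ot\F_m\to\F_{n+m}$, and $M_{n,m}^*=\Delta_{n,m}$. For $n\ge1$ we have the standard antipode identities
\begin{equation}\label{anti}
\sum_{j+k=n}(-1)^jM_{j,k}(W_j\ot1)\Delta_{j,k}=0=\sum_{j+k=n}(-1)^kM_{j,k}(1\ot W_k)\Delta_{j,k}.
\end{equation}
Indeed, the $j$-th term on the left sums $T_\sigma$ over the $\sigma$ that decrease on $[1,j]$ and increase on $[j+1,n]$. Each such $\sigma$ occurs for exactly two consecutive values of $j$. The right side is the mirror image.

We encode a representation on a space $K$ by the row $A\colon H\ot K\to K$, $A(e_i\ot\xi)=a_i\xi$. If $p$ is the projection onto $\ker(1+T)$, the relations become
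\begin{equation}\label{row}
A^*A=1+(1\ot A)T(1\ot A^*),\qquad A(1\ot A)p=0.
\end{equation}
Put $A^{[0]}=1$ and $A^{[n]}=A(1\ot A^{[n-1]})$. By (\ref{ker}) there is a unique $A_n\colon\F_n\ot K\to K$ with $A_nP_n=A^{[n]}$. Its adjoint is $A_n^*=A^{[n]*}$, and
\begin{align}
A_n(1\ot A_m)&=A_{n+m}M_{n,m},\label{mult}\\
A^*A_n&=(1\ot A_{n-1})\Delta_{1,n-1}+(1\ot A_n)C_{n,1}(1_n\ot A^*).\label{rule}
\end{align}
To obtain (\ref{rule}), apply (\ref{row}) $n$ times to $A^*A^{[n]}$ and use the equality $P_n=(1\ot P_{n-1})(1+T_1+\dots+T_1\cdots T_{n-1})$. The Fock representation $\pi_F$ is given by $A=\bigoplus_mM_{1,m}$ on $\F=\bigoplus_m\F_m$. In it $A_n=\bigoplus_mM_{n,m}$.

For the rest of this section $A$ is the Fock row, and we fix a $C^1$ path $T=T(t)$, $0\le t\le1$, of braided operators with
\begin{equation}\label{hyp}
-1\le T(t)<1,\qquad \dim\ker(1+T(t))\ \text{constant}.
\end{equation}
Then $p$ is $C^1$ in $t$. By (\ref{ker}), the ranks of $P_n$ and $\sum_ip_i$ add up to $d^n$. Both ranks are lower semicontinuous, so both are constant. Hence the spaces $\F_n$ have orthonormal bases that are $C^1$ in $t$. All constants below are independent of $t$.

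\begin{lemma}\label{decay}
There are $\theta\in(0,1)$ and $\kappa\ge1$ such that
\[
\|M_{n,m}\|\le\kappa,\qquad \|A_n\|\le\kappa,\qquad \|C_{n,m}|_{E_n\ot E_m}\|\le\theta^{nm-1},\qquad \omega_n\le\theta^{\lfloor n^2/4\rfloor-1}.
\]
\end{lemma}
\begin{proof}
Suppose that $\xi\in E_2\ot H$ and $\|T_1T_2\xi\|=\|\xi\|$. Since $T<1$, we get $T_2\xi=-\xi$ and then $T_1\xi=-\xi$, so $\xi=0$. By compactness $\|C_{2,1}|_{E_2\ot H}\|\le\theta^4$ for some $\theta\in(0,1)$. Crossing two factors at a time gives $\|C_{k,1}|_{E_k\ot H}\|\le\theta^{4\lfloor k/2\rfloor}$.

An $(n,m)$-shuffle $\sigma$ is determined by a partition $\lambda$, where the $j$-th factor of the second group crosses $\lambda_j$ factors of the first. Move the factors of the second group one at a time. By the block rule the $j$-th move acts on $E_{\lambda_j}\ot H$. So on $E_n\ot E_m$ we have $\|T_\sigma\|\le\theta^{2(|\lambda|-\lambda_1')}$, where $\lambda_1'$ is the number of parts. Moving the first group instead gives $\|T_\sigma\|\le\theta^{2(|\lambda|-\lambda_1)}$. Since $\lambda_1+\lambda_1'\le|\lambda|+1$, the geometric mean gives
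\[
\|T_\sigma|_{E_n\ot E_m}\|\le\theta^{|\lambda|-1}.
\]
This bounds $C_{n,m}$, and hence $W_n$. Finally, $\|M_{n,m}\|^2$ is the spectral radius of $\Sigma_{n,m}$ on $E_n\ot E_m$. It is at most $\kappa^2:=\sum_\lambda\theta^{|\lambda|-1}<\infty$, the sum being over all partitions.
\end{proof}

For $\|T\|<1$ and $n=1$ the next estimate is due to Bo\.zejko \cite{boz}; see also \cite{dn}.

\begin{lemma}\label{inv}
There is $\rho\ge1$ such that $\|u\|\le\rho\|\Delta_{n,m}u\|$ for all $n,m$ and $u\in\F_{n+m}$. Thus $M_{n,m}$ has a right inverse of norm at most $\rho$.
\end{lemma}
\begin{proof}
Let $\rho_{n,m}$ be the best constant. For fixed $n,m$ it is bounded in $t$. Fix $n\ge1$ and put
\[
b_k=\sum_{j=0}^k(-1)^jM_{n+k-j,j}(1\ot W_j)\Delta_{n+k-j,j}.
\]
By the second identity in (\ref{anti}), $\|b_k\|\le\varepsilon_k:=\kappa^2\sum_{j>k}\theta^{\lfloor j^2/4\rfloor-1}$. By associativity and the first identity in (\ref{anti}),
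\[
u=\sum_{k=0}^mM_{n+k,m-k}(b_k\ot1)\Delta_{n+k,m-k}u.
\]
Moreover,
\[
\|\Delta_{n+k,m-k}u\|\le\rho_{n,k}\|(1\ot\Delta_{k,m-k})\Delta_{n,m}u\|\le\rho_{n,k}\kappa\|\Delta_{n,m}u\|.
\]
Hence $\rho_{n,m}\le\kappa^2\sum_{k\le m}\varepsilon_k\rho_{n,k}$. Choose $k_0$ with $\kappa^2\sum_{k>k_0}\varepsilon_k\le\frac12$. Then $\sup_m\rho_{n,m}\le c\max_{k\le k_0}\rho_{n,k}$, where $c=2\kappa^2\sum_k\varepsilon_k$. The mirror argument gives the same bound in the first index. Therefore $\rho_{n,m}\le c^2\max_{l,k\le k_0}\rho_{l,k}$.
\end{proof}

Put $B=(1\ot A)p$, so that $AB=0$, and let $R=A^*A+BB^*$.

\begin{lemma}\label{gap}
The operator $R$ is invertible on $H\ot\F$, and $\|R^{-1}\|$ is bounded in $t$.
\end{lemma}
\begin{proof}
For $\xi\in H\ot\F$ let $\xi_n=(1\ot A_{n-1}^*)\xi$. Then $\xi_1=\xi$ and $\|\xi_n\|\le\kappa\|\xi\|$. The adjoint of (\ref{rule}) gives
\[
\|M_{1,n-1}\xi_n\|\le\kappa\|A\xi\|+\kappa\theta^{n-1}\|\xi_{n+1}\|.
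\]
Let $n\ge2$. In $H\ot\F_{n-1}$ the orthogonal complement of $\ker M_{1,n-1}$ is the range of $\Delta_{1,n-1}$. By (\ref{ker}) it is also the kernel of $p_1$, which we regard as a map into $H^{\ot2}\ot\F_{n-2}$. Lemma~\ref{inv} and compactness give constants $\gamma_n$ with
\[
\|\zeta\|\le\rho\|M_{1,n-1}\zeta\|+\gamma_n\|p_1\zeta\|.
\]
This inequality persists after tensoring with $\F$, and $p_1\xi_n=(1_2\ot A_{n-2}^*)B^*\xi$. Consequently
\[
\|\xi_n\|\le c_n(\|A\xi\|+\|B^*\xi\|)+\rho\kappa\theta^{n-1}\|\xi_{n+1}\|.
\]
This also holds for $n=1$, since $M_{1,0}=1$. Combining the first $N$ of these inequalities, we get
\[
\|\xi\|\le c_N'(\|A\xi\|+\|B^*\xi\|)+\kappa(\rho\kappa)^N\theta^{N(N-1)/2}\|\xi\|.
\]
For large $N$ the last coefficient is less than $\frac12$.
\end{proof}

We now introduce a transform that solves the linearised relations. Put
\[
A_j^{(r)}=(1_r\ot A_j)C_{j,r}\colon\F_j\ot H^{\ot r}\ot\F\to H^{\ot r}\ot\F.
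\]
By the block rule, (\ref{mult}) holds for the $A_j^{(r)}$ too. Let $Z\colon H^{\ot r}\ot\F\to H^{\ot s}\ot\F$ be an operator on the algebraic direct sum, possibly unbounded, that shifts the grading of $\F$ by a fixed integer. Define
\[
\Psi(Z)=\sum_{j\ge0}A_j^{(s)}(1_j\ot Z)A_j^{(r)*},\qquad
\Phi(Z)=\sum_{j\ge0}(-1)^jA_j^{(s)}(W_j\ot Z)A_j^{(r)*}.
\]
Both sums are finite on each $H^{\ot r}\ot\F_m$.

\begin{lemma}\label{psi}
The maps $\Psi$ and $\Phi$ are mutually inverse, $\Psi(Z^*)=\Psi(Z)^*$, and $\Psi(Zp)=\Psi(Z)p$ if $r=2$. Moreover,
\begin{equation}\label{key}
\Psi(Z)(1_r\ot A)-A_1^{(s)}(1\ot\Psi(Z))C_{r,1}=\Psi\bigl(Z(1_r\ot A)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from (\ref{mult}) and (\ref{anti}). The second is clear, and the third follows from the block rule. Next, apply $C_{r,j}(1_r\ot\,\cdot\,)$ to the adjoint of (\ref{rule}) with $n=j$. By the block rule,
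\[
A_j^{(r)*}(1_r\ot A)=M_{1,j-1}(1\ot A_{j-1}^{(r)*})C_{r,1}+(1_j\ot1_r\ot A)A_j^{(r+1)*},
\]
where the first term is absent for $j=0$. Multiply on the left by $A_j^{(s)}(1_j\ot Z)$, use $A_j^{(s)}M_{1,j-1}=A_1^{(s)}(1\ot A_{j-1}^{(s)})$, and sum over $j$.
\end{proof}

With a dot denoting $d/dt$, put
\begin{gather}
J=AR^{-1},\qquad Z_1=\Phi\bigl((1\ot A)\dot T(1\ot A^*)\bigr),\qquad Z_2=-\Phi\bigl(A(1\ot A)\dot pp\bigr),\nonumber\\
X=\Psi\bigl(\tfrac12JZ_1J^*A+Z_2B^*R^{-1}\bigr).\label{field}
\end{gather}
In the last line $r=1$, so $\|A_j^{(r)}\|\le\kappa\theta^{j-1}$. By Lemmas~\ref{decay} and~\ref{gap}, all these series converge in norm uniformly in $t$, and $\|X\|$ is bounded in $t$.

\begin{proposition}\label{ode}
The Fock spaces of the $T(t)$ can be identified with one graded Hilbert space in such a way that $A(t)$ is $C^1$ in norm and $\dot A=X$.
\end{proposition}
\begin{proof}
First identify the spaces by arbitrary $C^1$ orthonormal bases of the $\F_n$. Let $X_0$ be the derivative of $A$, taken in each degree, and let $Y=\Phi(X_0)$, so that $X_0=\Psi(Y)$. Formula (\ref{key}) with $Z=Y^*$ and with $Z=Y$ gives
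\begin{align*}
X_0^*A-(1\ot A)T(1\ot X_0^*)&=\Psi(Y^*A),\\
X_0(1\ot A)-A(1\ot X_0)T&=\Psi(Y(1\ot A)).
\end{align*}
Differentiate the first relation in (\ref{row}), and use the first of these equalities and its adjoint. We obtain $\Psi(Y^*A+A^*Y)=(1\ot A)\dot T(1\ot A^*)$. Now differentiate the second relation in (\ref{row}) and multiply it on the right by $p$. Since $Tp=-p$, we obtain $\Psi(YB)=-A(1\ot A)\dot pp$. Thus
\[
Y^*A+A^*Y=Z_1,\qquad YB=Z_2.
\]
As $AB=0$, the operator $R$ commutes with $A^*A$ and $BB^*$. Hence
\[
1=J^*A+BB^*R^{-1},\qquad JA^*A=A.
\]
The range of $A$ is $\bigoplus_{n\ge1}\F_n$, which contains the range of $Y$. So $JA^*Y=Y$, and therefore $YJ^*+JY^*=JZ_1J^*$. With $y=\frac12(YJ^*-JY^*)$ we get
\[
Y=YJ^*A+YBB^*R^{-1}=\tfrac12JZ_1J^*A+Z_2B^*R^{-1}+yA.
\]
Apply $\Psi$ and use (\ref{key}) with $Z=y$. This gives
\[
X_0=X+GA-A(1\ot G),\qquad G=\Psi(y).
\]
The operator $G$ preserves each $\F_n$, where it is skew-adjoint and continuous in $t$. So $\dot U=GU$, $U(0)=1$, defines grading-preserving unitaries. The derivative of $U^*A(1\ot U)$ is $U^*X(1\ot U)$, and this is the expression (\ref{field}) built from $U^*A(1\ot U)$.

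After this change of identification, $\dot A=X$ in each degree. Since $\|X\|$ is bounded, $A(t)$ is Lipschitz in norm. Then each $A_j(t)$ is norm continuous, and by uniform convergence so is $X(t)$. Hence $\dot A=X$ holds in norm.
\end{proof}

It remains to see that the solution of this equation stays in the $C^*$-algebra of its initial value.

\begin{theorem}\label{stab}
Let $T(t)$, $0\le t\le1$, be a $C^1$ path of braided operators satisfying (\ref{hyp}). Then a grading-preserving unitary between the Fock spaces carries $\mathbf F_{T(0)}$ onto $\mathbf F_{T(1)}$.
\end{theorem}
\begin{proof}
Use the identification of Proposition~\ref{ode}. Let $\mathcal C$ be the $C^*$-algebra generated by all the $\mathbf F_{T(t)}$, taken in its universal representation. Let $u$ be a unitary commuting with $\mathbf F_{T(0)}$. For a rectangular matrix $x$ over $\mathcal C$ put $\delta(x)=\|(1\ot u)x-x(1\ot u)\|$. This seminorm vanishes on scalar matrices and satisfies
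\begin{gather*}
\delta(x^*)=\delta(1\ot x)=\delta(x),\qquad \delta(x^{-1})\le\|x^{-1}\|^2\delta(x),\\
\delta(xx')\le\delta(x)\|x'\|+\|x\|\delta(x').
\end{gather*}
By (\ref{mult}) and Lemma~\ref{inv}, $\delta(A_{n+m})\le\rho\kappa(\delta(A_n)+\delta(A_m))$. Halving $n$ repeatedly gives
\[
\delta(A_n)\le(2\rho\kappa)^{\lceil\log_2n\rceil}\delta(A).
\]
This bound grows polynomially in $n$. The $j$-th terms of the series in (\ref{field}) carry the exponentially small factors $\omega_j$ or $\theta^{j-1}$. Together with Lemma~\ref{gap}, this gives $\delta(X(t))\le c\,\delta(A(t))$ with $c$ independent of $t$. Since $\delta(A(0))=0$, we have
\[
\delta(A(t))\le c\int_0^t\delta(A(s))\,ds.
\]
By Gronwall's lemma $\delta(A(1))=0$. As $u$ was arbitrary, $\mathbf F_{T(1)}\subset\mathbf F_{T(0)}''\cap\mathcal C$. In the universal representation the right side equals $\mathbf F_{T(0)}$, by the Hahn--Banach theorem. Reversing time gives the opposite inclusion.
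\end{proof}

\section{Fock representation.}
Now $T$ is any braided operator with $\|T\|\le1$, and the estimates of Sec.~1 are no longer available. Put
\[
I_n=\{u\in H^{\ot n}: T_iu=u\text{ for all }i<n\}\subset E_n.
\]
We first identify the obstruction to bounded representations.

\begin{proposition}\label{none}
If $I_n\ne0$ for all $n$, then there is no bounded representation.
\end{proposition}
\begin{proof}
Let $A$ be a bounded representation. For $m\le n$ we have on $E_n\ot K$
\[
A_m^*A_n=\sum_{k=0}^m(\Sigma_{m-k,k}\ot A_{n-m+k})(1_{m-k}\ot C_{n-m+k,k})(1_n\ot A_k^*).
\]
This follows by induction on $m$: apply $1_m\ot A^*$, and use (\ref{rule}) together with
\[
\Sigma_{l,k}=\Sigma_{l,k-1}\ot1+(\Sigma_{l-1,k}\ot1)(1_{l-1}\ot C_{1,k}).
\]
In particular $A_m^*A_m=\sum_k\Sigma_{m-k,k}(1_{m-k}\ot N_k)$, where $N_k=(1_k\ot A_k)C_{k,k}(1_k\ot A_k^*)$.

Take a unit vector $\eta\in I_n\ot K$. For $m\le n$ put, with the ordinary inner product,
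\[
\beta_m=\langle(1_{n-m}\ot A_m^*A_m)\eta,\eta\rangle,\qquad \nu_m=\langle(1_{n-m}\ot N_m)\eta,\eta\rangle.
\]
Every $T_\sigma$ fixes $\eta$, so $\beta_m=\sum_k\binom mk\nu_k$ and $\nu_0=1$. On $I_m\ot K$ we have $A_m=A^{[m]}/m!$, and $C_{m,m}$ maps $I_m\ot H^{\ot m}$ into $H^{\ot m}\ot I_m$. Hence $|\beta_m|,|\nu_m|\le\|A\|^{2m}/m!$.

Letting $n\to\infty$ along a subsequence, we get infinite sequences with the same properties. The functions $\beta(z)=\sum\beta_mz^m$ and $\nu(z)=\sum\nu_mz^m$ are entire, and the binomial relation says that
\[
\nu(z)=\frac1{1+z}\,\beta\Bigl(\frac z{1+z}\Bigr).
\]
So $\nu$ tends to $0$ at infinity and vanishes by Liouville's theorem. This contradicts $\nu_0=1$.
\end{proof}

In the following lemmas we assume that $I_N=0$ for some $N$.

\begin{lemma}\label{super}
$\omega_n^{1/n}\to0$.
\end{lemma}
\begin{proof}
Fix $r$ with $r!>d^{Nr}$. Let $\Gamma$ be the operator $T_\sigma$ that reverses the order of $r$ blocks of length $N$. We claim that
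\[
\vartheta:=\|\Gamma|_{E_N^{\ot r}}\|<1.
\]
Otherwise $\Gamma^*\Gamma\xi=\xi$ for some nonzero $\xi\in E_N^{\ot r}$. Let $Q$ be the projection onto the range of $1-T^2$. A vector of $E_N$ killed by all $Q_i$ is fixed by all $T_i^2$ and orthogonal to all $\ker(1+T_i)$, so it lies in $I_N=0$. Thus $\sum_iQ_i$ is injective on $E_N$, and some vector
\[
\eta=(Q_{i_1}\ot\dots\ot Q_{i_r})\xi
\]
is nonzero. By the block rule $\Gamma^*\Gamma\eta=\eta$. Let $x_b,y_b$ be the two adjacent factors of the $b$-th block on which $Q_{i_b}$ acts.

Call an ordering $o$ of the $Nr$ factors \emph{admissible} if it keeps the order within each original block. Let $\eta_o=T_\sigma\eta$, where $\sigma$ produces the ordering $o$. All crossings of this $\sigma$ are crossings of $\Gamma$. So $T_\sigma$ is a right factor of $\Gamma$, and $\|\eta_o\|=\|\eta\|$. For a self-adjoint contraction, $\|T_i\zeta\|=\|\zeta\|$ implies $T_i^2\zeta=\zeta$. We obtain the following two properties, the second by the block rule.
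\begin{itemize}
\item[(a)] Suppose that the positions $i,i+1$ of $o$ hold factors of different blocks, and that $o'$ exchanges them. Then $T_i\eta_o=\eta_{o'}$ and $T_i\eta_{o'}=\eta_o$. In particular $Q_i\eta_o=0$.
\item[(b)] If these positions hold $x_b,y_b$, then $Q_i\eta_o=\eta_o$.
\end{itemize}
For $\tau\in S_r$ consider the following admissible ordering. First come the factors preceding the $x_b$ in their blocks, then
\[
x_1,\dots,x_r,\ y_{\tau(1)},\dots,y_{\tau(r)},
\]
and then the remaining factors. The first and last groups are ordered independently of $\tau$. Denote the resulting vector by $\eta_\tau$.

Let $\tau(k)=b\ne\tau'(k)$. Apply to $\eta_\tau$ and $\eta_{\tau'}$ the same operators $T_i$, moving $x_b$ to the end of the $x$'s and the $k$-th of the $y$'s to the front of the $y$'s. By (a), this does not change their inner product. Now $x_b$ is followed by $y_b$ in the first vector and by $y_{\tau'(k)}$ in the second. By (b) and (a) the two vectors are orthogonal. So we have $r!$ pairwise orthogonal nonzero vectors in a space of dimension $d^{Nr}$. This contradiction proves the claim.

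Now let $\Gamma_s$ reverse $r$ blocks of length $sN$, and cut each block into $s$ pieces of length $N$. We can carry out $\Gamma_s$ in three stages. First collect the $j$-th pieces of all blocks, for each $j=1,\dots,s$. Then apply $\Gamma^{\ot s}$. Finally reassemble the blocks in reverse order. No two factors cross twice, so $\|\Gamma_s|_{E_{sN}^{\ot r}}\|\le\vartheta^s$. Since $W_{rsN}=\Gamma_sW_{sN}^{\ot r}$, we get
\[
\omega_{rsN}\le\vartheta^s\omega_{sN}^r.
\]
The limit $\omega=\lim\omega_n^{1/n}$ exists because $\omega_{n+m}\le\omega_n\omega_m$. It satisfies $\omega^{rN}\le\vartheta\omega^{rN}$, so $\omega=0$.
\end{proof}

\begin{lemma}\label{bdd}
The Fock representation is bounded. For every bounded representation there is $c\ge1$ such that $\|A_n\|\le c^n$, both on $\F_n\ot K$ and on $E_n\ot K$.
\end{lemma}
\begin{proof}
Fix $n$ with $\omega_n<1$. Wick ordering by (\ref{rule}) gives
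\[
(AA^*)^n=A^{[n]}W_nA^{[n]*}+\sum_{k<n}A^{[k]}b_kA^{[k]*},
\]
with scalar matrices $b_k$ that depend only on $T$. In the Fock representation let $\alpha$ be the norm of $AA^*$ on $\F_0\oplus\dots\oplus\F_m$. Then $\alpha^n\le\omega_n\alpha^n+\sum_{k<n}\|b_k\|\alpha^k$. So $\alpha$ is bounded independently of $m$.

Since $A_n=A^{[n]}P_n^{-1}$ and $A_n^*=A^{[n]*}$, for the second claim it suffices to bound $g_n=\|P_n^{-1}|_{E_n}\|$ exponentially. If $j+k=n$, then $P_n^{-1}M_{j,k}$ equals $P_j^{-1}\ot P_k^{-1}$ followed by the orthogonal projection onto $E_n$. Multiplying the first identity in (\ref{anti}) by $P_n^{-1}$, we get
\[
g_n\le\omega_ng_n+\sum_{0<j<n}g_jg_{n-j}.
\]
Thus $g_n\le2\sum_{0<j<n}g_jg_{n-j}$ for large $n$. Since $\sum_{0<j<n}n^2j^{-2}(n-j)^{-2}<7$, induction gives $g_n\le c_0^n/(14n^2)$ for $n\ge1$, provided $c_0$ is large enough.
\end{proof}

Fix a bounded representation $A$ on $K$, and let $\mathcal C$ be the unital $C^*$-algebra it generates. By Lemmas~\ref{super} and~\ref{bdd}, the series
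\[
D(z)=\sum_{k\ge0}(-z)^kA_kW_kA_k^*
\]
defines an entire function with values in $\mathcal C$. The recursion in the next proof is a version, for arbitrary representations, of the factorisations on Fock space that go back to Zagier \cite{zag}.

\begin{lemma}\label{pos}
For $0\le z<1$ the operator $D(z)$ is positive and invertible.
\end{lemma}
\begin{proof}
In this proof we use the ordinary norms on tensor products. Define
\[
\Xi_m=\sum_{k\ge0}(-z)^k(1_m\ot A_k)C_{k,m}(W_k\ot1_m)A_{k+m}^*\colon K\to H^{\ot m}\ot K,
\]
so that $\Xi_0=D(z)$. Apply $1_m\ot A^*$ and expand each $A^*A_k$ by (\ref{rule}). The second terms of (\ref{rule}) sum to $\Xi_{m+1}$. The first terms sum to
\[
\sum_{k\ge0}(-z)^{k+1}(1_{m+1}\ot A_k)C_{k+1,m}(W_{k+1}\ot1_m)A_{k+m+1}^*.
\]
We have $C_{k+1,m}(W_{k+1}\ot1_m)=(C_{1,m}\ot1_k)C_{k,m+1}(W_k\ot1_{m+1})$, since both sides are reduced expressions of the same permutation. Therefore
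\[
(1_m\ot A^*)\Xi_m=(1-zC_{1,m})\Xi_{m+1}.
\]
The operator $1-zC_{1,m}$ is invertible. So $D(z)\xi=0$ implies $\Xi_m\xi=0$ for all $m$. Multiplying by $W_m$, we get
\[
\sum_{k\ge0}(-z)^k(1_m\ot A_k)W_{k+m}A_{k+m}^*\xi=0.
\]
Thus the numbers $x_m=\|W_mA_m^*\xi\|$ satisfy $x_m\le\sum_{k\ge1}c^kx_{m+k}$. Also $x_m\le\omega_m\|A\|^m\|\xi\|$, so $s=\sup_m(3c)^mx_m$ is finite by Lemma~\ref{super}. The preceding inequality gives $s\le s/2$. Hence $\|\xi\|=x_0=0$.

This argument applies to every representation of $\mathcal C$. If the self-adjoint element $D(z)$ were not invertible, some state of $\mathcal C$ would vanish on $D(z)^2$. Its GNS vector would then be killed by $D(z)$, which is impossible. Positivity follows by continuity from $D(0)=1$.
\end{proof}

\begin{lemma}\label{sum}
For $0\le z<1$ we have $\sum_{n\ge0}z^nA_n(1\ot D(z))A_n^*=1$.
\end{lemma}
\begin{proof}
Consider the following power series with values in the bounded linear maps of $\mathcal C$:
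\[
\Psi_z(y)=\sum_nz^nA_n(1\ot y)A_n^*,\qquad \Phi_z(y)=\sum_n(-z)^nA_n(W_n\ot y)A_n^*.
\]
The second is entire. By Lemma~\ref{bdd} the first has a radius of convergence $z_0>0$. By (\ref{mult}) and (\ref{anti}) they are mutually inverse for $|z|<z_0$. Since $D(z)=\Phi_z(1)$, it suffices to prove that $z_0\ge1$.

Suppose that $z_0<1$. By Lemma~\ref{pos}, $D(z)\ge\varepsilon>0$ on $[0,z_0]$. For $0\le z<z_0$ the map $\Psi_z$ is positive and $\Psi_z(D(z))=1$, so $\Psi_z(1)\le1/\varepsilon$. The Cauchy--Schwarz inequality gives $\|\Psi_z\|\le\|\Psi_{|z|}(1)\|\le1/\varepsilon$ for all complex $z$ with $|z|<z_0$. Thus $\Phi_z^{-1}$ is bounded on this disc, and $\Phi_z$ is invertible on a neighbourhood of its closure. Then $\Psi_z$ extends analytically to a larger disc, a contradiction.
\end{proof}

These lemmas allow us to construct the Poisson transform.

\begin{theorem}\label{faith}
Let $T$ be braided and $\|T\|\le1$. The relations (\ref{wick}), (\ref{quad}) have a bounded representation if and only if $I_N=0$ for some $N$. In this case the Fock representation is bounded, $\mathbf A_T$ exists, and $\pi_F\colon\mathbf A_T\to\mathbf F_T$ is an isomorphism.
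\end{theorem}
\begin{proof}
The criterion follows from Proposition~\ref{none} and Lemma~\ref{bdd}. Let $\pi$ be a bounded representation with row $A$, and let $0<z<1$. By Lemmas~\ref{pos} and~\ref{sum},
\[
V\xi=\bigoplus_{n\ge0}z^{n/2}\bigl(1\ot D(z)^{1/2}\bigr)A_n^*\xi
\]
defines an isometry $V\colon K\to\F\ot K$. The operator $\pi_F(a_i^*)$ pairs the first tensor factor with $e_i$, and $A_n^*=(1\ot A_{n-1}^*)A^*$. Hence
\[
(\pi_F(a_i^*)\ot1)V=z^{1/2}V\pi(a_i^*).
\]
For a Wick ordered monomial $x=a_{i_1}\cdots a_{i_n}a_{j_1}^*\cdots a_{j_m}^*$ this gives
\[
V^*(\pi_F(x)\ot1)V=z^{(n+m)/2}\pi(x).
\]
These monomials span the $*$-algebra. Letting $z\to1$, we obtain $\|\pi(x)\|\le\|\pi_F(x)\|$ for every element $x$ of it.
\end{proof}

\begin{corollary}\label{comp}
The algebra $\mathbf A_T$ is constant, up to isomorphism, on each connected component of the set
\[
\{T\text{ braided}:\ -1\le T<1,\ \dim\ker(1+T)=k\}.
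\]
The isomorphisms commute with the gauge actions $a_i\mapsto za_i$, $|z|=1$. For each $d$, only finitely many isomorphism classes occur in the range $-1\le T<1$.
\end{corollary}
\begin{proof}
Here $I_2=0$, so $\mathbf A_T=\mathbf F_T$ by Theorem~\ref{faith}. The set is semialgebraic. Hence it has finitely many components, and two points of one component are joined by a continuous semialgebraic path in it \cite[Ch.~2]{bcr}. Such a path is piecewise analytic, with Puiseux expansions at the break points. It therefore becomes piecewise $C^1$ after a change of parameter, and Theorem~\ref{stab} applies to each piece.
\end{proof}

Applied to the TCCR with $\mu\in(-1,1)$, these statements give both theorems of \cite{ps}. Applied to the path $tT$, $0\le t\le1$, Corollary~\ref{comp} proves the stability conjecture.

\begin{corollary}\label{conj}
If $T$ is braided and $\|T\|<1$, then $\mathbf A_T\simeq\mathcal E_d$ and the Fock representation of $\mathbf A_T$ is faithful. In particular, this holds for the $q_{ij}$-CCR whenever all $|q_{ij}|<1$.
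\end{corollary}

\begin{corollary}
For the $q_{ij}$-CCR with arbitrary $|q_{ij}|\le1$ and all $q_{ii}\ne1$, the Fock representation of $\mathbf A_T$ is faithful.
\end{corollary}
\begin{proof}
Suppose that a word has a nonzero coefficient in a vector of $I_{d+1}$. Then so do all its rearrangements. One of them contains two adjacent equal letters $i$, which forces $q_{ii}=1$. Hence $I_{d+1}=0$.
\end{proof}

\begin{remark}
Neither the strict inequality nor the dimension condition in (\ref{hyp}) can be dropped. For $d=1$, the operator $T=-1$ gives $M_2(\mathbb C)$, while $T=0$ gives the Toeplitz algebra. Next let $d=2$, $q_{11}=q_{22}=0$ and $|q_{12}|=1$. Then $\dim\ker(1+T)=1$ for all $q_{12}$, but $\mathbf A_T$ has a character only when $q_{12}=1$. We do not classify the algebras $\mathbf A_T$ when $1$ is an eigenvalue of $T$.
\end{remark}

\end{document}
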